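\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{On packing stability for symplectic four-manifolds with rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symplectic manifold has packing stability if its volume can be filled by $k$ equal balls for every large $k$. Edtmair proved this for compact connected four-manifolds with smooth boundary. He also found a counterexample whose boundary is $C^{1,\alpha}$ for every $\alpha<1$, and left open what happens in between.

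We prove that packing stability holds as soon as the boundary is $C^{2,\alpha}$ for some $\alpha>0$. The critical H\"older exponent is therefore exactly $2$. We do not decide the endpoint itself. The proof uses a quantity for area-preserving maps that resembles the perimeter of toric domains; a bound on this perimeter becomes a bound on the number of commutators.
\end{abstract}

\maketitle

\section{Introduction}

Whether one symplectic manifold embeds in another depends on much more than volume. For packings by many small balls, however, the finer obstructions often disappear. Let $M$ be a symplectic four-manifold of finite volume $\vol(M)=\frac12\int_M\omega^2$. The {\bf packing number} $p_k(M)$ is the supremum of the fractions of $\vol(M)$ that can be covered by $k$ disjoint, symplectically embedded, equal closed balls in the interior of $M$. We say that $M$ has {\bf packing stability} if $p_k(M)=1$ for all large $k$.

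Biran \cite{biran} discovered this phenomenon for closed four-manifolds with rational symplectic class, and Buse, Hind and Opshtein \cite{bho} removed the rationality assumption. Cristofaro-Gardiner and Hind \cite{ch} showed that it can fail for open manifolds. So the answer depends on the boundary. The best results on both sides are due to Edtmair.

\begin{theorem}[{\cite[Theorems A and C]{edtmair}}]\label{thm:ed}
\leavevmode
\begin{enumerate}
\item Every compact connected symplectic four-manifold with $C^\infty$ boundary has packing stability.
\item There is a star-shaped domain in $\R^4$ without packing stability whose boundary is $C^{1,\alpha}$ for every $\alpha<1$.
\end{enumerate}
\end{theorem}

Edtmair raises the question of whether counterexamples exist in class $C^2$ or higher \cite[\S1.3]{edtmair}. He expects his method to extend to some finite differentiability, but not to reach the $C^2$ threshold. Our main result locates the transition.

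By a {\bf domain with $C^{2,\alpha}$ boundary} we mean a compact region in a smooth symplectic four-manifold that is bounded by a closed embedded $C^{2,\alpha}$ hypersurface. No contact type condition is imposed.

\begin{theorem}\label{thm:main}
Let $\alpha>0$. Every connected domain with $C^{2,\alpha}$ boundary has packing stability.
\end{theorem}

Thus packing stability always holds in class $C^r$ for $r>2$, and can fail for every $r<2$. The classes $C^2$ and $C^{1,1}$ remain open; see Section~\ref{sec:end}.

Edtmair used packing stability to bound the error in the Weyl law for ECH capacities of smooth domains. His deduction now applies more widely.

\begin{corollary}\label{cor:weyl}
If $X\subset\R^4$ is a domain with $C^{2,\alpha}$ boundary, then its ECH capacities satisfy $c_k(X)=2\sqrt{k\vol(X)}+O(1)$.
\end{corollary}

\subsection{Volume, perimeter and commutators}

Our argument has a parallel in an idea of Cristofaro-Gardiner, Holm, Mandini and Pires \cite{chmp}. A convex toric domain of finite type is obtained from a triangle of size $b$ by removing triangles of sizes $b_1,\dots,b_n$. They show that the only possible accumulation point of its ellipsoid embedding function is determined by two numbers: the volume, which is proportional to $b^2-\sum b_i^2$, and the {\bf perimeter} $3b-\sum b_i$. The number $n$ of pieces does not enter. They also interpret the perimeter as the second term in the Weyl law, a point of view developed in \cite{cmm}.

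Similar bookkeeping applies to an area-preserving map that has been broken into pieces supported in discs of areas $a_i$. The Calabi invariant of a piece scales like $a_i^2$ and plays the part of volume. The linear sum $\sum a_i$ plays the part of perimeter. Proposition~\ref{prop:perimeter} says that a nested decomposition with bounded perimeter can be absorbed in a bounded number of commutators, however many stages it has. A H\"older derivative is enough to produce such a decomposition.

To state the outcome, let $\G(U)$ be the group of smooth, compactly supported, area-preserving diffeomorphisms of an open set $U\subset\R^2$. Write $[\,\cdot\,]_\alpha$ for the H\"older seminorm, and $3Q$ for the concentric triple of a square $Q$.

\begin{theorem}\label{thm:alg}
For each $0<\alpha\le1$ there is an integer $N$ with the following property. Let $Q$ be an open square of side $\ell$, and let $g\in\G(Q)$ satisfy
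\begin{equation}\label{eq:brick}
\Cal(g)=0,\qquad \ell^\alpha[Dg]_\alpha\le\tfrac1{100}.
\end{equation}
Then for every $\varepsilon>0$ we can write $g=ce$, where $c$ is a product of $N$ commutators in $\G(3Q)$, and $e$ is generated by a Hamiltonian $H$ supported in $3Q$ with $|H|<\varepsilon$.
\end{theorem}

All maps here are smooth. What matters is that $N$ does not depend on their higher derivatives. The error $e$ is harmless for packing problems, since it costs arbitrarily little volume.

\subsection{Relation to earlier work}

The link between packings and commutators is Edtmair's. So is the idea of factoring a boundary holonomy into conjugates of a half-rotation and cutting the manifold accordingly \cite[\S1.5]{edtmair}. We use his Theorem~\ref{thm:ed}(1) as a black box, applied to a smooth part of $M$.

Passing to smaller scales in order to produce commutators goes back to Mather \cite{mather}. The displacement identities that we use are classical; see \cite{bip}. The new ingredients are Theorem~\ref{thm:alg}, the packing of a toric domain with a cusp, and the reduction of a rough boundary to these two statements.

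\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects our tools. We prove Theorem~\ref{thm:alg} in Section~\ref{sec:alg}. Removing a piece from a smooth domain so that the rest stays smooth creates a cusp, and Section~\ref{sec:cusp} shows that such a piece can still be filled. In Section~\ref{sec:smooth} we move all the roughness of $\partial M$ into finitely many disc maps. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:weyl} in Section~\ref{sec:proof}, and discuss the endpoint in Section~\ref{sec:end}.

\section{Preliminaries and tools}\label{sec:prelim}

\subsection{Commutator length}

A {\bf disc} is the interior of a closed disc in $\R^2$ with piecewise smooth boundary. A {\bf multidisc} is a finite union of discs with disjoint closures. We write $|U|$ for area. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=dH$, and $\phi_H$ denotes the time-one map.

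We use the following standard facts about a disc $V$.
\begin{itemize}
\item The group $\G(V)$ is simply connected, and its elements are generated by compactly supported Hamiltonians.
\item Any two symplectic embeddings of the closure of a multidisc into $V$ differ by an element of $\G(V)$.
\item The map $\Cal(\phi_H)=\iint H\,\omega\,dt$ is a homomorphism on $\G(V)$. By Banyaga's theorem \cite{banyaga}, every element of its kernel is a finite product of commutators.
\end{itemize}

\begin{definition}
Let $U$ be a multidisc. An element of $\G(U)$ is {\bf $\varepsilon$-small} if it is generated by a Hamiltonian $H$ supported in $U$ with $|H|<\varepsilon$. For $g\in\G(U)$, let $\cl_U(g)$ be the least $N$ such that, for every $\varepsilon>0$, the map $g$ is a product of $N$ commutators in $\G(U)$ and an $\varepsilon$-small element.
\end{definition}

The function $\cl_U$ is subadditive, and it is invariant under conjugation and inversion. Suppose that $g'$ is obtained from a product $g$ by conjugating one factor, or by exchanging two adjacent factors. Then $\cl_U(g'g^{-1})\le1$. Commutators with disjoint supports can be merged, so for disjoint $U_i\subset U$ and $g_i\in\G(U_i)$ we have
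\begin{equation}\label{eq:max}
\cl_U\Big(\prod_i g_i\Big)\le\max_i\cl_{U_i}(g_i).
\end{equation}

\subsection{Generating functions}

A compactly supported area-preserving map $g(x,y)=(X,Y)$ that is $C^1$-close to the identity has a unique compactly supported generating function $S$, defined by
\[
X-x=\partial_2S(X,y),\qquad Y-y=-\partial_1S(X,y).
\]
Conversely, every $C^2$-small $S$ defines such a map. The seminorms $[Dg]_\alpha$ and $[\nabla^2S]_\alpha$ are comparable, with absolute constants.

The isotopy defined by $uS$, for $0\le u\le1$, has Hamiltonian $(X,Y)\mapsto S(X,y)$. After a fixed change of time parameter this gives a Hamiltonian $H^g$ that generates $g$ and has compact support in any prescribed time interval. It depends smoothly on $g$, and it is uniformly small when $g$ is close to the identity. If $g$ is changed in a small disc, then $H^g$ changes only near that disc.

\begin{lemma}\label{lem:frag}
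Fix a disc $V$ and $\ell>0$. List in any order the squares $Q_1,\dots,Q_m$ of side $\ell$ that are centered on $\frac\ell4\Z^2$ and satisfy $\frac12Q_i\cap\overline V\ne\emptyset$. If $h\in\G(V)$ and $\rho=\|h-\id\|_{C^1}$ is small enough, then $h=b_1\cdots b_m$ with $b_i\in\G(Q_i)$ and
\[
\|b_i-\id\|_{C^1}\le C'\rho,\qquad [Db_i]_\alpha\le C[Dh]_\alpha+C'\rho .
\]
Here $C$ is absolute, and $C'$ depends only on $\ell$ and $V$.
\end{lemma}

\begin{proof}
Let $S$ be the generating function of $h$. Choose a partition of unity $\chi_i$ on $\overline V$ subordinate to the squares $\frac12Q_i$, and let $h_i$ be defined by $S_i=(\chi_1+\dots+\chi_i)S$. We have $\|S_i\|_{C^2}\le C'\rho$ and $[\nabla^2S_i]_\alpha\le[\nabla^2S]_\alpha+C'\rho$. Put $b_i=h_{i-1}^{-1}h_i$, with $h_0=\id$. This map is supported within distance $C'\rho$ of $\frac12Q_i$, and it satisfies the stated bounds.
\end{proof}

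\subsection{Moving the boundary}

A {\bf flow tube} in a hypersurface is an embedded copy of $\overline D\times[0,1]$, where $D$ is a disc and the segments $\{z\}\times[0,1]$ are characteristics. Following the characteristics from one end to the other gives the {\bf holonomy} of the tube. The next lemma is standard; compare \cite{edtmair}.

\begin{lemma}\label{lem:iso}
Let $X^u$, for $u\in[0,1]$, be a smooth family of smooth compact domains. Suppose that the boundaries $\partial X^u$ differ only in a compact part of the interior of a family of flow tubes, and that the holonomy of these tubes is independent of $u$. Then $X^0$ and $X^1$ are symplectomorphic.
\end{lemma}

\begin{proof}
Since the holonomy is constant, there are diffeomorphisms $\iota^u:\partial X^0\to\partial X^u$ that preserve characteristics and equal the identity outside a compact part of the interior of the tube. On a tube, $\omega$ is determined by its restriction to one end. So $(\iota^u)^*\omega$ is independent of $u$.

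It follows that the one-form $\omega(\partial_u\iota^u,\cdot)$ pulls back to a closed form with compact support in a three-ball. It is therefore the differential of a compactly supported function. Extend this function to an ambient Hamiltonian whose differential along $\partial X^u$ is $\omega(\partial_u\iota^u,\cdot)$. The resulting flow carries $X^0$ to $X^u$.
\end{proof}

A {\bf box} for a smooth domain $X$ is a chart $D\times[0,\tau]\times(-\delta,\delta)$, with $D$ a round disc and coordinates $(z,t,s)$, in which
\[
\omega=dx\wedge dy+ds\wedge dt,\qquad X=\{s\le0\}.
\]
Given $H\in C_c^\infty(D\times(0,\tau))$ with $|H|<\delta$, we write $X*H$ for the domain obtained by replacing $\{s\le0\}$ with $\{s\le H\}$. The holonomy of its boundary across the box is the time-$\tau$ map of $H$.

\begin{lemma}\label{lem:alex}
If $H$ and $H'$ generate the same map and $|H|,|H'|<\delta/4$, then $X*H$ and $X*H'$ are symplectomorphic.
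\end{lemma}

\begin{proof}
The loop $(\phi_H^t)^{-1}\phi^t_{H'}$ is generated by a Hamiltonian $A$ with $|A|<\delta/2$. Center $D$ at the origin. The Hamiltonians $r^2A_t(z/r)$, for $0<r\le1$, also generate loops. For very small $r$ we finish contracting the loop by a rescaled copy of a fixed contraction. This gives a contraction through loops whose Hamiltonians $A^u$ all satisfy $|A^u|<\delta/2$.

The functions $H_t+A^u_t\circ(\phi_H^t)^{-1}$ join $H'$ to $H$. They generate the same map and are smaller than $\delta$ in absolute value, so Lemma~\ref{lem:iso} applies.
\end{proof}

\subsection{Lenses and toric domains}

For a compactly supported function $K\ge0$ on $\R^2$, define the {\bf lens}
\[
\Lambda(K)=\{(z,t,s): 0<t<1,\ 0<s<K(z)\}.
\]
We regard a radial function as a function of the area coordinate $\pi|z-z_0|^2$.

\begin{lemma}\label{lem:std}
Let $K\ge0$ be smooth, radial and compactly supported, with $K'=-\frac12$ on a round disc $D_0$ about its center. Let $U$ be an open half of $D_0$. Fix bump functions $\beta_0,\dots,\beta_{4N}$ of integral one, supported in consecutive time intervals. Then any product $c$ of $N$ commutators in $\G(U)$ is generated by a Hamiltonian
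\begin{equation}\label{eq:std}
-4N\beta_0(t)K+\sum_{l=1}^{4N}\beta_l(t)\,K\circ h_l^{-1},\qquad h_l\in\G(U).
\end{equation}
\end{lemma}

\begin{proof}
The map $\sigma=\phi_K$ rotates $D_0$ by half a turn. So it displaces $U$, and $\sigma^2$ commutes with $\G(U)$. For $a,b\in\G(U)$, the map $\sigma a^{-1}\sigma^{-1}$ commutes with $b$, and hence
\[
[a,b]=[[a,\sigma],b]=(a\sigma a^{-1})\,\sigma^{-1}\,(b\sigma b^{-1})\,(ba\,\sigma^{-1}a^{-1}b^{-1}).
\]
Writing $\sigma^{-1}=\sigma\cdot\sigma^{-2}$, we see that $[a,b]$ is a product of four conjugates of $\sigma$, times $\sigma^{-4}$. Now multiply $N$ such identities.
\end{proof}

We call \eqref{eq:std} a {\bf standard Hamiltonian} for $c$. Its negative term, which we call the {\bf dent}, does not depend on $c$. Take each $\beta_l$ to be positive on an open interval. Then the region between $s=0$ and the graph of each positive term is symplectomorphic to $\Lambda(K)$, whatever $h_l$ may be.

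For $\Omega\subset\R^2_{\ge0}$, let $X_\Omega$ be the preimage of $\Omega$ under $(\pi|z_1|^2,\pi|z_2|^2)$. Suppose that $\Omega$ is bounded, relatively open, and closed under decreasing either coordinate. Then every compact subset of $X_\Omega$ embeds symplectically in $\operatorname{int}\Omega\times(0,1)^2$. This is Traynor's trick \cite{traynor,schlenk}.

A polygon with rational vertices can be cut into triangles that are integral affine copies of the standard triangle of size $1/n$, for any sufficiently divisible $n$. By Traynor's trick, the toric domain over such a polygon is fully packed by balls of capacity $1/n$. In the same way, $p_{i^2}(B^4)=1$ for every positive integer $i$.

\section{From finite perimeter to bounded commutator length}\label{sec:alg}

In the next proposition the sum $\sum|U_j|$ is the perimeter. Notice that the bound does not involve $n$.

\begin{proposition}\label{prop:perimeter}
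Let $U_0\supset U_1\supset\dots\supset U_n$ be multidiscs, and let $f_j\in\G(U_j)$ satisfy
\[
\cl_{U_j}(f_jf_{j+1}^{-1})\le N_0\qquad(0\le j<n).
\]
If $V\supset\overline{U_0}$ is a disc with $|V|>\sum_j|U_j|$, then $\cl_V(f_0f_n^{-1})\le2N_0+4$.
\end{proposition}

\begin{proof}
Choose discs $E_0,\dots,E_n$ with disjoint closures in $V$, arranged in a row, and symplectic embeddings $\iota_j:\overline{U_j}\to E_j$. Choose discs $V_j\subset V$ containing $E_j\cup E_{j+1}$, so that those with indices of the same parity are disjoint. Let $\hat f_j=\iota_{j*}f_j$. Then
\[
\hat f_j\hat f_{j+1}^{-1}=\iota_{j*}(f_jf_{j+1}^{-1})\cdot(\iota_{j*}f_{j+1})(\iota_{j+1*}f_{j+1})^{-1}.
\]
The two copies of $f_{j+1}$ on the right are conjugate in $\G(V_j)$. Hence $\cl_{V_j}(\hat f_j\hat f_{j+1}^{-1})\le N_0+1$.

The maps $\hat f_j$ commute with each other, so
\[
\hat f_0\hat f_n^{-1}=\prod_{j\text{ even}}\hat f_j\hat f_{j+1}^{-1}\cdot\prod_{j\text{ odd}}\hat f_j\hat f_{j+1}^{-1}.
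\]
By \eqref{eq:max}, each of the two products has $\cl_V\le N_0+1$. Finally, $\hat f_0$ and $\hat f_n$ are conjugate to $f_0$ and $f_n$ in $\G(V)$. This accounts for two more commutators.
\end{proof}

Call a map $g\in\G(Q)$ that satisfies \eqref{eq:brick} a {\bf brick} of size $\ell$, and call $2Q$ its {\bf cell}. The definition is invariant under translation and scaling. We now show that the area occupied by a brick can be halved at bounded cost.

\begin{lemma}\label{lem:half}
There are $N_0$ and $\ell<1$, depending only on $\alpha$, with the following property. For every brick $g\in\G(Q)$ of size $1$ there are bricks $k_1,\dots,k_{m'}$ of size $\ell$ such that
\[
\cl_{2Q}\big(g\,(k_1\cdots k_{m'})^{-1}\big)\le N_0 .
\]
The closures of their cells are disjoint and lie in $2Q$, and these cells have total area at most $\frac12|2Q|$.
\end{lemma}

\begin{proof}
We will choose first $\ell$ and then $\rho>0$, both small. Constants called $C$ are absolute, and those called $C'$ may depend on $\ell$.

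\step{Step 1: Removing the large scales.}
By the Arzel\`a--Ascoli theorem, the bricks in $\G(Q)$ form a precompact set in the $C^1$ topology. So there is a finite set of bricks such that every brick $g$ can be written as $g=g_*h$, with $g_*$ in this set and
\[
\|h-\id\|_{C^1}\le\rho,\qquad [Dh]_\alpha\le C,\qquad\Cal(h)=0 .
\]
By Banyaga's theorem, $\cl_{2Q}(g_*)$ is bounded on the finite set.

\step{Step 2: Stacking.}
Lemma~\ref{lem:frag} gives $h=b_1\cdots b_m$ with $m\le25\ell^{-2}$. Each $b_i$ is supported in a square of side $\ell$. If $\rho$ is small then $[Db_i]_\alpha\le C$, and $\|b_i-\id\|_{C^1}\le C'\rho$.

Divide the $b_i$ into $m'\le\frac14\ell^{-2}+1$ groups of at most $100$ elements. For small $\ell$ we can choose squares $P_1,\dots,P_{m'}$ of side $\ell$ whose doubles have disjoint closures in $2Q$. These doubles have total area at most $1+4\ell^2\le2$.

Translate every member of the $j$-th group to $P_j$, and let $k_j'\in\G(P_j)$ be the product of the translates. Each translation is a conjugation in $\G(2Q)$. So $h$ and $k_1'\cdots k'_{m'}$ differ by a number of commutators that depends only on $\ell$. Since $k_j'$ has at most $100$ factors,
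\begin{equation}\label{eq:gain}
\ell^\alpha[Dk_j']_\alpha\le C\ell^\alpha .
\end{equation}
Fix $\ell$ so that the right side is at most $\frac1{200}$.

\step{Step 3: Correcting the Calabi invariants.}
The numbers $c_j=\Cal(k_j')$ sum to zero, and $|c_j|\le C'\rho$. Let $Z_j$ be translates of a fixed bump function of integral one, with $Z_j$ supported in $P_j$. Put $k_j=k_j'\phi_{Z_j}^{-c_j}$. For small $\rho$ these maps are bricks.

The product $\prod_j\phi_{Z_j}^{c_j}$ becomes the identity when all its factors are translated to $P_1$. It is therefore a product of at most $m'$ commutators. All of our bounds depend only on $\ell$ and $\rho$, and hence only on $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By scaling, assume that $Q$ has side $1$. Apply Lemma~\ref{lem:half} to $g$, then to each of the resulting bricks, and so on. Let $f_j$ be the product of the bricks in generation $j$, and let $U_j$ be the union of their cells. Thus $f_0=g$ and $|U_j|\le4\cdot2^{-j}$.

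By \eqref{eq:max} we have $\cl_{U_j}(f_jf_{j+1}^{-1})\le N_0$. Since $\sum|U_j|\le8<|3Q|$, Proposition~\ref{prop:perimeter} gives $\cl_{3Q}(gf_n^{-1})\le2N_0+4$ for every $n$.

The map $f_n$ is a product of disjoint bricks of size $\ell^n$, so it is $C\ell^{2n}$-small. Letting $n\to\infty$ gives $\cl_{3Q}(g)\le2N_0+4$.
\end{proof}

\section{Filling a lens with a cusp}\label{sec:cusp}

The profile $K$ in Lemma~\ref{lem:std} has to be smooth if the dented domain is to be smooth. The lens $\Lambda(K)$ then has a cusp along its edge. The corresponding toric domain is not of finite type, and Theorem~\ref{thm:ed} does not apply to it.

We get around this by exchanging the two toric coordinates. The cusp then becomes a narrow spike on an ellipsoid, and the spike has finite perimeter.

\begin{proposition}\label{prop:lens}
There is a smooth nonincreasing profile $K\ge0$, supported in $[0,2]$ and with $K'=-\frac12$ on $[0,\frac12]$, such that $p_q(\Lambda(K))=1$ for some $q$.
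\end{proposition}

\begin{proof}
Choose a continuous function $G$ on $[0,\infty)$ that is smooth on $(0,\infty)$, is supported in $[0,1)$, and satisfies
\[
\int G=0,\qquad G'<1,\qquad G(y)=G(0)-\frac{\gamma}{\log(1/y)}\quad\text{near }0,
\]
with $\gamma>0$. The bound on $G'$ is arranged by multiplying by a small constant.

\step{Step 1: The spike has bounded commutator length.}
Let $\chi\ge0$ be a smooth function that equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$. For $j\ge1$ put
\[
G_j(y)=G(y)+\chi(2^jy)\big(\gamma_j-G(y)\big),
\]
where the constant $\gamma_j$ is chosen so that $\int G_j=0$. Each $G_j$ is a smooth radial Hamiltonian, and $G_j\to G$ uniformly. We claim that there are a disc $V$ and an integer $N'$ with
\begin{equation}\label{eq:spike}
\cl_V(\phi_{G_j})\le N'\qquad\text{for all }j.
\end{equation}

For $0<y\le1$ we have $|G(2^{-j}y)-G(2^{-j})|\le Cj^{-2}\log(1/y)$. Hence $|\gamma_j-G(2^{-j})|\le Cj^{-2}$. The difference $B_j=G_{j+1}-G_j$ has integral zero and is supported in the disc of area $2^{-j}$. The function $B_j(2^{-j}y)$ is constant for $y\le\frac14$, and it is $O(j^{-2})$ in every $C^k$ norm. Therefore $\phi_{B_j}=g^n$, where $g$ is a brick of size comparable to $2^{-j/2}$, and $n\le C2^jj^{-2}$.

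Let $U_j$ be the round disc of area $Cj^{-2}$ about the origin, with $C$ large. It contains $n$ disjoint translates of the tripled square of $g$. Let $g_1=g,g_2,\dots,g_n$ be the corresponding translates of $g$. Choose $T\in\G(U_j)$ with $Tg_iT^{-1}=g_{i+1}$ for $i<n$. Setting $w=\prod_i g_i^{\,n-i}$, we have
\[
g^n=[w,T]\,g_1g_2\cdots g_n .
\]
By Theorem~\ref{thm:alg} and \eqref{eq:max}, it follows that $\cl_{U_j}(\phi_{B_j})\le N+1$.

The perimeter $\sum|U_j|$ is finite. Apply Proposition~\ref{prop:perimeter} to the maps $\phi_{G_J-G_j}$ for $1\le j\le J$, and apply Banyaga's theorem to $\phi_{G_1}$. This proves \eqref{eq:spike}.

\step{Step 2: The profile.}
For small $\kappa>0$, put
\[
L(y)=1-2y+\kappa G(y/\kappa),\qquad 0\le y\le\tfrac12 .
\]
Then $L'<-1$. Let $K$ be the inverse function of $L$, extended by zero. It equals $(1-x)/2$ for $x\le1-2\kappa$.

To see that $K$ is smooth at $x=L(0)$, set $u=1/\log(\kappa/y)$. Near that point,
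\[
x=L(0)-\kappa\gamma u-2\kappa e^{-1/u},\qquad K=\kappa e^{-1/u}.
\]
Extend $e^{-1/u}$ by zero to $u\le0$. Then $u$ is a smooth function of $x$, and so is $K$.

Let $\Omega=\{(x,y)\in\R^2_{\ge0}:y<\frac12,\ x<L(y)\}$. The lens $\Lambda(K)$ contains $\operatorname{int}\Omega\times(0,1)^2$ as a subset of full volume. By Traynor's trick, it suffices to show that $p_q(X_\Omega)=1$ for some $q$.

\step{Step 3: Trading the spike for cones.}
Let $X_j$ be the smooth compact toric domain defined in the same way with $G_j$ in place of $G$. It has the same volume as $X_\Omega$, and it lies in dilates of $X_\Omega$ whose ratio tends to $1$. Let $E$ be the ellipsoid $\{\pi|z_1|^2+2\pi|z_2|^2\le1\}$.

Use the coordinates $s=\pi|z_1|^2+2\pi|z_2|^2-1$, $t=\arg z_1/2\pi$, and $z=e^{-4\pi it}z_2$. They give a box for $E$ in which $t\in\R/\Z$, $\pi|z|^2<\frac14$ and $|s|<\frac12$. In this box, $\partial X_j$ is the graph of the time-independent function $\kappa G_j(\pi|z|^2/\kappa)$.

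Let $\xi(s)$ be a cutoff that equals $1$ for $|s|\le\frac14$. We use two kinds of ambient Hamiltonian flow.
\begin{itemize}
\item The flow of $\xi(s)\Psi(z)$ takes the graph of $h(z)$ to the graph of $h\circ\phi_\Psi^{-1}$.
\item The flow of $\xi(s)\Gamma(t)h(z)$ takes the graph of $\beta(t)h(z)$ to the graph of $(\beta+\Gamma')(t)\,h(z)$. So we may replace the time profile $\beta$ by any other with the same integral.
\end{itemize}

Choose a rational number $a$, comparable to $\kappa$, such that an open half $U$ of the round disc of area $a/2$ about the origin contains a translate of $\sqrt\kappa\,V$. The two flows and \eqref{eq:spike} show that $X_j\cong E*H$, where $H$ has compact support in time, $|H|\le C\kappa$, and $\cl_U(\phi_H)\le N'$.

Let $K_0(y)=\frac12\max(a-y,0)$. Let $K_1\ge0$ be a smooth approximation to $K_0$ that agrees with it on $[0,a/2]$. Write $\phi_H=ce$, where $c$ is a product of $N'$ commutators in $\G(U)$ and $e$ is as small as we like. Fix $\kappa$ so small that Lemma~\ref{lem:alex} applies; this choice is independent of $j$. We may then replace $H$ by a small Hamiltonian for $e$, followed by a standard Hamiltonian for $c$ with profile $K_1$.

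So $X_j$ contains $4N'$ disjoint copies of $\Lambda(K_1)$ and, disjoint from these, any prescribed compact subset of the interior of the dented ellipsoid. By the second flow above, the dented ellipsoid is symplectomorphic to the toric domain with profile $x=1-2y-4N'K_1(y)$.

Now let $K_1\to K_0$ and $j\to\infty$. The moment images of the pieces converge to $4N'$ triangles and one further polygon. All of these have rational vertices, and their total area equals that of $\Omega$. The limiting pieces are fully packed by balls of one common capacity. Hence $p_q(X_\Omega)=1$ for some $q$.
\end{proof}

\section{Passing to a smooth boundary}\label{sec:smooth}

We now show that, up to a small loss of volume, a rough domain is a fixed smooth domain modified in finitely many boxes. It is important that the sizes of the boxes are chosen before the parameter $\theta$ below.

\begin{proposition}\label{prop:local}
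Let $M$ be a connected domain with $C^{2,\alpha_0}$ boundary, and let $0<\alpha<\alpha_0\le1$. There are $\tau,\delta>0$ and finitely many pairs of concentric round discs $D_j'\Subset D_j$ with the following property. For every $\theta>0$ there are
\begin{enumerate}
\item a smooth connected compact domain $X$ with disjoint boxes $D_j\times[0,\tau]\times(-\delta,\delta)$, and
\item smooth domains $M_n\subset M$ with $\vol(M_n)\to\vol(M)$,
\end{enumerate}
such that each $M_n$ is symplectomorphic to the result of inserting Hamiltonians $H^{g_j}$ in the boxes of $X$. The maps $g_j\in\G(D_j')$ depend on $n$ and satisfy $\|g_j-\id\|_{C^{1,\alpha}}<\theta$.
\end{proposition}

\begin{proof}
In a smooth tubular neighborhood of a nearby smooth hypersurface, $Y=\partial M$ is the graph of a $C^{2,\alpha_0}$ function $F$, and $M$ lies below it. For a function $f$ near $F$, let $Y_f$ be its graph and $M_f$ the domain that it bounds.

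Choose smooth functions $F_n<F$ that converge to $F$ in $C^2$ and are bounded in $C^{2,\alpha_0}$. Put $M_n=M_{F_n}$. For any sequence of functions with these convergence and boundedness properties, the holonomies between fixed transversals converge uniformly and are bounded in $C^{1,\alpha_0}$.

\step{Step 1: Choosing the boxes.}
Parametrize the characteristics of $Y$ by a unit vector field. Choose $T$ so that all orbit segments of length $10T$ are embedded. Cover $Y$ by finitely many Darboux charts $(z,t,s)$ in which $M$ is a subgraph $\{s\le H(z,t)\}$. A {\bf section} is the part of $Y$ lying over $\overline D\times\{t_0\}$ in such a chart, for a round disc $D$.

As in \cite{bw}, we can find finitely many disjoint sections, over discs $D_j$, such that every orbit segment of length $T$ crosses one of them over a smaller concentric disc $D_j'$. Indeed, choose compact subsets of the charts that cover $Y$, and treat them one at a time. For each point of the current set, place a small section slightly ahead on its orbit and away from the sections already chosen. By compactness, finitely many suffice. Shift them slightly to distinct values of $t$, so that they are disjoint.

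Suppose $f$ is smooth and near $F$. In the chart of the $j$-th section, $Y_f$ is the graph of a function $H$. Put $t_0=0$. Then the map
\[
(z,t,s)\mapsto\big(\phi_H^t(z),\ t,\ s+H_t(\phi_H^t(z))\big)
\]
defines a box for $M_f$ over $D_j$. Fix $\tau$ and $\delta$ so small that, for all $f$ near $F$, these boxes are defined, have disjoint closures, and are crossed in time less than $T$.

Given maps $\mathbf g=(g_j)$ with $g_j\in\G(D_j')$ close to the identity, let $M(f,\mathbf g)$ be obtained from $M_f$ by inserting $H^{g_j}$ in the $j$-th box. Between points outside the boxes, the characteristics of its boundary follow those of $Y_f$, except that they jump by $g_j$ on crossing the $j$-th section.

\step{Step 2: Absorbing a local change.}
For each $p\in Y$ choose an embedded orbit segment through $p$ as follows. It begins and ends outside the boxes. After passing $p$ and leaving any box that contains $p$, it crosses some section over $D_j'$. We call this crossing the {\bf target}. The choice of $T$ makes this possible.

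Take a thin flow tube around the segment, and a neighborhood $O_p$ of $p$ whose orbits stay well inside the tube. This description persists for the boundary of $M(f,\mathbf g)$ whenever $f$ is $C^2$-close to $F$ and $\mathbf g$ is $C^1$-close to the identity.

Let $f^u$ be a path of such functions that changes only over a compact subset of $O_p$. Let $\psi^u$ be the holonomy from the start of the tube to the target, including any jumps on the way. The map $\psi^0(\psi^u)^{-1}$ is area-preserving and has compact support in a small disc around the target. Extend it by the identity, and set
\begin{equation}\label{eq:update}
g_j^u=g_j\circ\psi^0\circ(\psi^u)^{-1},
\end{equation}
leaving the other maps unchanged.

Since $g_j^u\psi^u=g_j\psi^0$, the holonomy through the whole tube is independent of $u$. The boundary of $M(f^u,\mathbf g^u)$ changes only inside the tube. By Lemma~\ref{lem:iso}, all these domains are symplectomorphic.

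\step{Step 3: Conclusion.}
Fix a finite partition of unity $\chi_1,\dots,\chi_m$ subordinate to the sets $O_p$. For large $n$ and $n_*$, pass from $F_n$ to $F_{n_*}$ by adding the functions $\chi_i(F_{n_*}-F_n)$ one at a time. Start with $\mathbf g=\id$, and update $\mathbf g$ by \eqref{eq:update} at each stage.

By induction over these $m$ stages, the maps $g_j$ are bounded in $C^{1,\alpha_0}$, and they converge uniformly to the identity as $n,n_*\to\infty$. By interpolation they converge in $C^{1,\alpha}$. In particular they remain $C^1$-close to the identity, as the next stage requires.

We obtain $M_n\cong M(F_{n_*},\mathbf g)$. Now fix a large $n_*$, put $X=M_{n_*}$, and discard finitely many $n$.
\end{proof}

\section{The existence of full packings}\label{sec:proof}

We now assemble the pieces. The plan is to cut $M$ into a smooth domain and finitely many lenses, neither of which depends on the accuracy of the approximation. We then adjust the size of the lenses so that every piece holds a whole number of balls.

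\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\partial M$ be $C^{2,\alpha_0}$, and fix $0<\alpha<\alpha_0$. Take $N$ from Theorem~\ref{thm:alg}, take $K$ and $q$ from Proposition~\ref{prop:lens}, and take $\tau,\delta,D_j,D_j'$ from Proposition~\ref{prop:local}.

Put $K_\lambda(x)=\lambda K(x/\lambda)$. This profile is nondecreasing in $\lambda$. Its lens is a dilate of $\Lambda(K)$, with volume $\lambda^2v$ where $v=\vol\Lambda(K)$.

\step{Step 1: Choosing the scale.}
For small $\ell$, let $Q_i$ be the squares of Lemma~\ref{lem:frag} for the disc $D_j'$. There is an absolute constant $C$ such that, for $\lambda_0=C\ell^2$, each $3Q_i$ lies in an open half of a round disc of area $\lambda_0/2$. Let $z_i$ be the center of that disc, and let $W_i$ be the round disc of area $5\lambda_0$ about $z_i$. For $\lambda\in[\lambda_0,2\lambda_0]$, the profile $K_\lambda$ centered at $z_i$ is supported in $W_i$. If $\ell$ is small, then $W_i\subset D_j$.

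Color the squares so that discs $W_i$ of the same color are disjoint. The number of colors needed is absolute. Order the squares by color, and assign three equal subintervals of $[0,\tau]$ to each color.

A standard Hamiltonian with profile $K_\lambda$ on one of these subintervals is bounded by $C_N\ell^2/\tau$, where $C_N$ depends only on $N$. Fix $\ell$ so that this is less than $\delta/4$. Then apply Proposition~\ref{prop:local} with $\theta$ very small.

\step{Step 2: Cutting $M$ into pieces.}
By Lemma~\ref{lem:frag}, each $g_j$ is a product of maps $b_i\in\G(Q_i)$ that are as close to the identity in $C^{1,\alpha}$ as we wish. Fix bump functions $Z_i$ of integral one supported in $Q_i$, and let $\mu_i=\Cal(b_i)$. Then $\phi_{Z_i}^{-\mu_i}b_i$ is a brick. By Theorem~\ref{thm:alg},
\[
b_i=\phi_{Z_i}^{\mu_i}\,c_i\,e_i,
\]
where $c_i$ is a product of $N$ commutators in $\G(3Q_i)$, and $e_i\in\G(3Q_i)$ is $\frac1n$-small. Pass to a subsequence of the $M_n$ along which every $\mu_i$ converges.

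Fix $\lambda\in[\lambda_0,2\lambda_0]$. Factors of the same color have disjoint supports, so we can generate them simultaneously. In the three subintervals assigned to a color, use
\begin{itemize}
\item small Hamiltonians for the maps $e_i$;
\item standard Hamiltonians with profile $K_\lambda$ for the maps $c_i$;
\item the Hamiltonians $\mu_iZ_i$, multiplied by a fixed bump function of $t$.
\end{itemize}
Altogether this gives a Hamiltonian that generates $g_j$. For small $\theta$ and large $n$, both it and $H^{g_j}$ are bounded by $\delta/4$. By Lemma~\ref{lem:alex}, inserting these new Hamiltonians in the boxes of $X$ again produces $M_n$, up to symplectomorphism.

Let $R_\lambda$ be the smooth connected domain obtained from $X$ by inserting only the dents and the limits of the terms $\mu_iZ_i$. It does not depend on $n$. The domain $M_n$ contains $J$ disjoint copies of $\Lambda(K_\lambda)$, where $J$ is $4N$ times the total number of squares. The boundary of what remains converges uniformly to that of $R_\lambda$. We conclude that every compact subset of
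\begin{equation}\label{eq:pieces}
\operatorname{int}R_\lambda\ \sqcup\ \bigsqcup_{J\text{ copies}}\Lambda(K_\lambda)
\end{equation}
embeds symplectically in $\operatorname{int}M$, and that
\[
\vol(R_\lambda)+J\lambda^2v=\vol(M).
\]

\step{Step 3: A uniform threshold.}
By Theorem~\ref{thm:ed}(1), each $\lambda$ belongs to one of the sets
\[
A_{k_0}=\{\lambda\in[\lambda_0,2\lambda_0]: p_k(R_\lambda)=1\text{ for all }k\ge k_0\}.
\]
By the Baire category theorem, some $A_{k_0}$ is dense in an open interval $I$. The domains $R_\lambda$ decrease as $\lambda$ increases, and their volume is continuous in $\lambda$. Approximating $\lambda\in I$ from above by points of $A_{k_0}$ shows that $I\subset A_{k_0}$.

\step{Step 4: Counting the balls.}
For every large $k$ there is a positive integer $i$ such that the solution $\lambda$ of
\[
\lambda^2v=q\,i^2\,\frac{\vol(M)}k
\]
lies in $I$. Indeed, the real numbers $i$ with this property form an interval whose length is proportional to $\sqrt k$.

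Each lens is fully packed by $q$ equal balls, and hence by $qi^2$ equal balls. These balls have volume $\vol(M)/k$. The volume of $R_\lambda$ is $k-Jqi^2$ times $\vol(M)/k$, and $k-Jqi^2\ge k_0$ for large $k$. So $R_\lambda$ is fully packed by $k-Jqi^2$ balls of the same size. By \eqref{eq:pieces}, $p_k(M)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
We follow Edtmair. ECH capacities are monotone under embeddings and scale with the symplectic form. They satisfy $c_k(A\sqcup A')=\max_{i+j=k}(c_i(A)+c_j(A'))$, and the asserted estimate holds for a ball \cite{hutchings}. So a finite disjoint union $Z$ of balls satisfies $c_k(Z)\ge2\sqrt{k\vol(Z)}-C_Z$.

Choose a ball $B$ that contains $X$ in its interior, and let $X'$ be the closure of $B\setminus X$. By Theorem~\ref{thm:main}, both $X$ and $X'$ are fully packed by finitely many balls. The first packing gives the lower bound on $c_k(X)$. The second gives
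\[
c_k(X)+2\sqrt{l\vol(X')}-C\le c_{k+l}(B)\qquad\text{for all }l.
\]
Taking $l=\lfloor k\vol(X')/\vol(X)\rfloor$ gives the upper bound.
\end{proof}

\section{Conjecture: what happens at the threshold}\label{sec:end}

The gain that drives our argument is the factor $\ell^\alpha$ in \eqref{eq:gain}. It allows us to stack small pieces, and this makes the perimeter a convergent geometric series. For a boundary that is only $C^2$ this factor is no longer available in a uniform way, and our argument says nothing.

On the other hand, second derivatives are bounded in class $C^{1,1}$, and Edtmair's counterexample lies just outside that class. We therefore expect the endpoint to belong to the stable side.

\begin{conjecture}
Every connected domain with $C^{1,1}$ boundary has packing stability.
\end{conjecture}

A proof along our lines would have to use cancellation between the pieces in Lemma~\ref{lem:half}, and not only their size.

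\end{document}
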